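\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[all]{xy}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand\Om{\Omega}
\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\F{\mathbb F}
\newcommand\bS{\mathbf S}
\newcommand\bD{\mathbf D}
\newcommand\bC{\mathbf C}
\newcommand\Map{\operatorname{Map}}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\Ext{\operatorname{Ext}}
\newcommand\Tor{\operatorname{Tor}}

\title[Loop spaces at large primes]{A product decomposition for the loop space of a finite complex at large primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a simply connected finite complex, and let $p\geq \frac12\dim X+2$ be an odd prime. We prove that $\Om X$ is $p$-locally a product of odd spheres and loop spaces of odd spheres if and only if its integral homology has no $p$-torsion. This establishes Anick's conjecture for every finite complex whose loop space homology has torsion at only finitely many primes. With no hypothesis on torsion, we show that $\Sigma^2\Om X$ is $p$-locally a wedge of spheres and Moore spaces. All reduced powers therefore vanish on $H^*(\Om X;\F_p)$, which answers a question of McGibbon and Wilkerson.

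The proofs rest on a theorem that realizes families of chain complexes over $X$ by families of wedges of Moore spaces. We apply it to the fiberwise suspension of the path fibration.
\end{abstract}

\maketitle

\section*{Introduction}

In this article we study the loop space of a finite complex at large primes by working with the whole path fibration. A loop space usually has cells in arbitrarily high dimensions, far beyond the range in which $p$-local homotopy theory is algebraic. The path fibration, regarded as a family of spaces over the complex, is governed instead by the cells of its base. We exploit this difference to obtain splittings that are valid in all dimensions at once.

Let $X$ be a simply connected finite complex, and let $r_q$ be the rank of $\pi_{q+1}(X)$. By the theorem of Milnor and Moore \cite{MM}, there is a rational equivalence
\begin{equation}\label{eqn:product}
\Om X\simeq \prod_{q\text{ odd}}(S^q)^{r_q}\times\prod_{q\text{ even}}(\Om S^{q+1})^{r_q}.
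\end{equation}
McGibbon and Wilkerson \cite{MW} proved that if $X$ is rationally elliptic, i.e., if the product is finite, then (\ref{eqn:product}) holds after localization at almost every prime $p$. The Steenrod algebra then acts trivially on $H^*(\Om X;\F_p)$, and they asked how much of this conclusion survives for the remaining, rationally hyperbolic, complexes.

Not all of it does, since Anick \cite{An86} and Avramov \cite{Av} constructed finite complexes whose loop space homology has $p$-torsion for every $p$. Anick \cite{An92} conjectured that, for any $X$ and almost all $p$, the space $\Om X$ is $p$-locally a product of the factors in (\ref{eqn:product}) and of the torsion spaces that Cohen, Moore and Neisendorfer found in the loops on Moore spaces. If $H_*(\Om X;\Z)$ has no $p$-torsion, the torsion spaces cannot occur, and the conjectured decomposition is (\ref{eqn:product}) itself.

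We prove that if $\dim X\leq 2p-4$, then (\ref{eqn:product}) holds at $p$ if and only if $H_*(\Om X;\Z)$ has no $p$-torsion (Theorem \ref{thm:main}). Anick's conjecture is thus true whenever the loop space homology has torsion at only finitely many primes (Corollary \ref{cor:anick}). In the same range of dimensions, and whether or not there is torsion, we show that $\Sigma^2\Om X$ is $p$-locally a wedge of spheres and Moore spaces. Hence the reduced powers always vanish on $H^*(\Om X;\F_p)$, and the Bockstein is the only obstruction to triviality of the Steenrod action (Theorem \ref{thm:steenrod}). This answers the question of McGibbon and Wilkerson. We make no assertion about product decompositions in the presence of $p$-torsion.

Three features of the decomposition theorem deserve comment. First, nothing is assumed about the cell structure of $X$ or about its Pontryagin algebra. Second, the bound on $p$ depends only on the dimension and is nearly optimal, since the theorem fails in dimension $2p+1$ (Example \ref{ex:sharp}). Finally, the theorem expresses all $p$-local homotopy groups of $X$ in terms of the numbers $r_q$ and the homotopy groups of spheres.

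Earlier results in the hyperbolic case use more information about $X$. Anick's conjecture has been verified for certain two-cones \cite{An89b}, for certain Poincar\'e duality complexes \cite{ST}, and for moment-angle complexes and related polyhedral products \cite{St}, \cite{SV}. The closest general statement that we know is due to Stanton and Vylegzhanin \cite[Section 2]{SV}, who build on \cite{An92}. They obtain (\ref{eqn:product}) in the absence of torsion, provided that the algebra $H_*(\Om X;\F_p)$ is generated in degrees less than $p$. Loop space homology need not be finitely generated \cite{Le}, however, so this proviso can fail at every prime. As for Steenrod operations on an arbitrary $\Om X$, Anick \cite{An89a} proved that $p^{\text{th}}$ powers vanish for large $p$. This is the case of the top reduced power on each class of even degree.

Our plan has a parallel in the work of Hess and Levi \cite{HL} on the loop space homology of a homotopy fiber. They construct a based-path object whose generators come from those of the base, define a comparison map on these generators, compatibly with the structure over the base up to coherent homotopy, and pass to the fiber only at the end. We work with spaces in place of chain Hopf algebras, and with $\infty$-categories in place of their operadic bookkeeping. The main steps are as follows.

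\begin{enumerate}
\item We equip spaces with a self-map that is stably multiplication by a primitive root mod $p$. Maps commuting with these self-maps agree with chain maps in a range of about $2p$ dimensions (Proposition \ref{prop:linear}).
\item We deduce that a family of $1$-connected chain complexes of finite type over $X$, even one that is unbounded above, is the family of chains on a family of wedges of Moore spaces (Theorem \ref{thm:realize}).
\item We apply this to the fiberwise suspension $E$ of the path fibration. Maps out of $E$ meet obstructions only on the cells of $X$. This allows us to map $\Sigma\Om X$ to the stage $J_{p-2}(M)$ of the James construction on a wedge of Moore spaces $M$ with the homology of $\Sigma \Om X$ (Theorem \ref{thm:compress}).
\item The sphere $S^{2n-1}$ is $p$-locally a retract of $\Om J_{p-2}(S^{2n})$. It follows that every $p$-local cohomology class of $\Om X$ of positive degree is induced from an odd sphere or from the loops on an odd sphere (Theorem \ref{thm:classes}).
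\end{enumerate}

Several ideas are borrowed. The algebraic nature of $p$-local homotopy in a range is the basis of Dwyer's tame homotopy theory \cite{Dw}, and the use of degree maps to separate Whitehead products by length is a familiar device. Step (2) was suggested by the algebraicity theorems of Franke and Pstr\k{a}gowski (see \cite{Ps}), in which unbounded objects become algebraic once only a bounded amount of coherence is required. The final passage from spherical generators to a product is the argument of Hilton, Serre and Baues \cite[Chapter V]{Ba}, as in \cite{An92} and \cite{SV}.

Section \ref{sec:prelim} collects the classical results that we use. Steps (1) and (2), which do not involve loop spaces, occupy section \ref{sec:scaled}, and step (3) is carried out in section \ref{sec:path}. In section \ref{sec:loops} we derive the results announced above and consider the special case of formal spaces. Two technical proofs are deferred to the appendix.

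\subsection*{Notation and conventions}
\begin{itemize}
\item We fix an odd prime $p$ and a positive integer $\lambda$ that is a primitive root mod $p$. We write $R=\Z_{(p)}$. A complex, without further qualification, is a CW complex.
\item A map is \emph{$q$-connected} if all of its homotopy fibers are $(q-1)$-connected.
\item We use the language of $\infty$-categories \cite{Lu}. Limits, colimits, fibers and cofibers are meant in the homotopical sense, and lifts are lifts up to homotopy.
\item The $\infty$-category of pointed spaces is denoted $\bS$, and the derived $\infty$-category of $R$ is denoted $\bD$. An $R$-module $A$ placed in degree $i$ is written $A[i]$. Since $R$ is a principal ideal domain, each object $Y$ of $\bD$ is equivalent to $\bigoplus_i H_i(Y)[i]$.
\item We let $C\colon\bS\to\bD$ denote reduced chains with coefficients in $R$. It preserves colimits and takes smash products to tensor products. Its right adjoint is $K=\Map(R,-)$. The unit of the adjunction is the composite
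$$N\to QN=\Om^\infty\Sigma^\infty N\to\Om^\infty(HR\wedge N)=KCN.$$
\item For $q\geq1$ we set $Z_q=S^q_{(p)}$ if $q$ is odd, and $Z_q=\Om S^{q+1}_{(p)}$ if $q$ is even.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

We begin with the obstruction theory for families of spaces over a complex. We then record the facts that we need about Moore spaces, the James construction and the Goodwillie tower.

\subsection{Families over a complex}

Let $X$ be a complex, regarded as an $\infty$-groupoid, and let $\bC$ be an $\infty$-category. A \emph{family} in $\bC$ over $X$ is a functor $F\colon X\to\bC$. Its value at $x$ is written $F_x$. Functors out of $\bC$ are applied to families pointwise, and an object of $\bC$ is identified with the constant family.

A family of spaces $N$ is the same thing as a fibration over $X$ with fibers $N_x$, and its limit $\Gamma(N)$ is the space of sections. For families $F$ and $G$ in $\bC$, the space of morphisms is
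\begin{equation}\label{eqn:nat}
\Map(F,G)\simeq\Gamma\big(x\mapsto\Map(F_x,G_x)\big).
\end{equation}
The next lemma follows by induction over the cells of $X$.

\begin{lem}\label{lem:lift}
Let $X$ be a complex of dimension at most $q$.
\begin{enumerate}
\item Every map $X\to Y'$ lifts along any $q$-connected map $Y\to Y'$.
\item Let $N\to N'$ be a morphism of families of spaces over $X$ that is pointwise $q$-connected. Then every section of $N'$ lifts to a section of $N$, and the lift may be prescribed over one vertex.
\end{enumerate}
\end{lem}

\subsection{Moore spaces and the James construction}

For an $R$-module $A$ and $i\geq 2$, let $M(A,i)$ be the simply connected Moore space with reduced integral homology $A$ in degree $i$. It is $p$-local, and we choose it to be a suspension whose cells, other than the base point, lie in dimensions $i$ and $i+1$.

\begin{defn}
A \emph{Moore wedge} is a pointed space equivalent to $\bigvee_{i\geq2}M(A_i,i)$ for some $R$-modules $A_i$.
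\end{defn}

If each $A_i$ is finitely generated, this is a wedge of $p$-local spheres and mod $p^r$ Moore spaces.

\begin{lem}\label{lem:hopf}
Let $M$ be a Moore wedge, and let $q\geq 2$. Every class in $H^q(M;R)$ is the image of the fundamental class under some map $M\to S^q_{(p)}$.
\end{lem}

\begin{proof}
We may treat each summand $M(A_i,i)$ separately. It has no cohomology in degree $q$ unless $i$ is $q-1$ or $q$, and in these cases its dimension is at most $q+1$. The map $S^q_{(p)}\to K(R,q)$ is $(q+1)$-connected, so Lemma \ref{lem:lift}(1) applies.
\end{proof}

Let $J(M)$ be the James construction on a connected pointed space $M$, and let $J_k(M)$ be the subspace of words of length at most $k$. There is a natural equivalence $J(M)\simeq\Om\Sigma M$ \cite{Ja}. If $M$ is simply connected, then $J(M)$ is obtained from $J_k(M)$, up to equivalence, by attaching cells of dimension at least $2k+2$. In particular,
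\begin{equation}\label{eqn:james}
J_{p-2}(M)\to\Om\Sigma M\quad\text{is $(2p-3)$-connected.}
\end{equation}
The following classical fact explains our interest in the stage $p-2$. A proof is included in the appendix.

\begin{lem}\label{lem:retract}
For every $q\geq1$ there is a map $\Om J_{p-2}(S^{q+1}_{(p)})\to Z_q$ that induces an isomorphism on $H^q(-;R)$.
\end{lem}

\subsection{The Goodwillie tower}

We need only the general form of the Taylor tower of the identity functor, and no information about its coefficients.

\begin{thm}[\cite{Go2}, \cite{Go3}]\label{thm:goodwillie}
For pointed spaces $N$ there is a natural tower
$$N\to\cdots\to P_lN\to P_{l-1}N\to\cdots\to P_1N=QN$$
with the following properties.
\begin{enumerate}
\item If $N$ is $r$-connected, where $r\geq1$, then $N\to P_lN$ is $\big((l+1)r+1\big)$-connected.
\item For each $l\geq2$ there are a spectrum $\Theta_l$ with an action of $\Sigma_l$ and a natural fiber sequence
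$$P_lN\to P_{l-1}N\to\Om^\infty\big((\Theta_l\wedge N^{\wedge l})_{h\Sigma_l}\big).$$
\end{enumerate}
\end{thm}

\section{Scaled spaces and realization of chain complexes}\label{sec:scaled}

Maps between Moore wedges differ from chain maps for two reasons: there are Whitehead products, and there are the higher stable stems. In section \ref{subsec:maps} we eliminate the short Whitehead products by means of a self-map. In section \ref{subsec:realize} we use a filtration to ensure that neither the long ones nor the stable stems come into play.

\subsection{Maps of scaled spaces}\label{subsec:maps}

For an $\infty$-category $\bC$, let $\bC^\psi=\operatorname{Fun}(\Delta^1/\partial\Delta^1,\bC)$. An object of $\bC^\psi$ is an object of $\bC$ together with an endomorphism, which we always call $\psi$. Homotopic endomorphisms give equivalent objects. The mapping space $\Map^\psi(U,N)$ in $\bC^\psi$ is the equalizer of
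$$\psi_*,\psi^*\colon\Map(U,N)\rightrightarrows\Map(U,N).$$
The adjoint functors $C$ and $K$ induce adjoint functors between $\bS^\psi$ and $\bD^\psi$. Multiplication by $\lambda$ is a natural endomorphism of the identity of $\bD$, and so defines a functor
$$\Lambda\colon\bD\to\bD^\psi,\qquad \Lambda Y=(Y,\lambda).$$

\begin{defn}
A \emph{scaled space} is an object $(N,\psi)$ of $\bS^\psi$ such that the $p$-localization of $\Sigma^\infty\psi$ is homotopic to multiplication by $\lambda$.
\end{defn}

If $N$ is scaled, then $(CN,C\psi)\simeq\Lambda CN$.

\begin{ex}\label{ex:scaled}
A suspension is scaled by the map of degree $\lambda$ on the suspension coordinate, and a wedge of scaled spaces is scaled. The complex $S^1\cup_{p^r}e^2$, viewed as a quotient of the unit disk in $\mathbb C$, is scaled by $z\mapsto z^\lambda$. Indeed, this map induces $\lambda$ on $H_1$, and a stable self-map of an odd-primary Moore space is determined by its effect on homology.
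\end{ex}

\begin{prop}\label{prop:linear}
Let $U$ and $N$ be scaled spaces. Suppose that $U$ is a complex of dimension at most $d$, and that $N$ is $p$-local and $(m-1)$-connected, where $m\geq3$. Then
$$C\colon\Map^\psi(U,N)\to\Map^\psi(CU,CN)$$
is $(m-d+2p-4)$-connected.
\end{prop}

The proof is in the appendix. The point is that $\psi_*$ acts by $\lambda^l$ on the $l^{\text{th}}$ layer of the Goodwillie tower, while $\psi^*$ acts by $\lambda$. The layers with $1<l<p$ therefore contribute nothing to the equalizer.

\subsection{Families of Moore wedges}\label{subsec:realize}

The estimate in Proposition \ref{prop:linear} depends only on $m-d$. It can thus be used for all the summands of a Moore wedge simultaneously, provided that no summand is allowed to map to a lower one. On chain complexes this restriction is vacuous.

\begin{prop}\label{prop:realize}
Let $X$ be a connected complex of dimension at most $2p-4$. Let $D$ be a family in $\bD$ over $X$ whose homology is concentrated in degrees at least $3$. Then there is a family $M$ in $\bS^\psi$ over $X$, all of whose values are $2$-connected scaled Moore wedges, such that $CM\simeq\Lambda D$ as families in $\bD^\psi$.
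\end{prop}

\begin{proof}
Choose $x_0\in X$. For $i\geq3$, let $U_i=M(H_i(D_{x_0}),i)$, scaled as a suspension.

Consider the $\infty$-category of towers $\cdots\to T_4\to T_3$ in $\bS^\psi$. Evaluation at $i$ has a left adjoint $F_i$, where $(F_iU)_m=U$ for $m\leq i$ and $(F_iU)_m=*$ for $m>i$. Let $W$ be the coproduct of the towers $F_iU_i$, for $i\geq3$. Then
$$W_m=\bigvee_{i\geq m}U_i$$
is a scaled, $(m-1)$-connected Moore wedge, and $CW_3\simeq\Lambda D_{x_0}$ in $\bD^\psi$.

The functor $T\mapsto CT_3$ induces a map of monoids
$$\Phi\colon\Map(W,W)\to\Map^\psi(CW_3,CW_3).$$
By the definition of $W$, its underlying map of spaces is the product over $i\geq 3$ of the composites
$$\Map^\psi(U_i,W_i)\to\Map^\psi(CU_i,CW_i)\to\Map^\psi(CU_i,CW_3).$$
The first map is $(2p-5)$-connected, by Proposition \ref{prop:linear} with $m=i$ and $d=i+1$. The cofiber of $CW_i\to CW_3$ has homology only in degrees less than $i$, so the space of maps from $CU_i$ to this cofiber is contractible. The second map is therefore an equivalence, and $\Phi$ is $(2p-5)$-connected.

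Since $2p-5\geq1$, the map $\Phi$ induces an isomorphism of monoids on $\pi_0$. Hence it restricts to a $(2p-5)$-connected map between the spaces of invertible elements, and
$$B\Phi\colon B\Aut(W)\to B\Aut(CW_3)$$
is $(2p-4)$-connected. Here the automorphisms of $CW_3$ are taken in $\bD^\psi$.

As $X$ is connected, the family $\Lambda D$ is classified by a map $X\to B\Aut(CW_3)$. By Lemma \ref{lem:lift}(1), this map lifts to $B\Aut(W)$. The lift is a family of towers, each equivalent to $W$, and we obtain $M$ by evaluating at $3$.
\end{proof}

Homology in degree $2$ can now be added by taking a cofiber.

\begin{thm}\label{thm:realize}
Let $X$ be a simply connected complex of dimension at most $2p-4$. Let $D$ be a family in $\bD$ over $X$ whose homology is concentrated in degrees at least $2$ and is finitely generated in degree $2$. Then there is a family $M$ of Moore wedges over $X$ such that $CM\simeq D$.
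\end{thm}

\begin{proof}
Let $D'=\tau_{\geq3}D$. The family $\tau_{\leq2}D$ is an ordinary local system placed in degree $2$. Since $X$ is simply connected, it is constant, say with value $A[2]$. Thus $D$ is the cofiber of a morphism of families $\delta\colon A[1]\to D'$.

By Proposition \ref{prop:realize}, there is a family $M'$ of $2$-connected scaled Moore wedges with $CM'\simeq\Lambda D'$. By Example \ref{ex:scaled}, there is a scaled space $U$, a finite wedge of circles and of complexes $S^1\cup_{p^r}e^2$, with $CU\simeq\Lambda(A[1])$. We may then regard $\Lambda\delta$ as a morphism $CU\to CM'$ of families in $\bD^\psi$. Proposition \ref{prop:linear}, with $m=3$ and $d=2$, shows that
$$\Map^\psi(U,M'_x)\to\Map^\psi(CU,CM'_x)$$
is $(2p-3)$-connected for all $x$. By (\ref{eqn:nat}) and Lemma \ref{lem:lift}(2), the morphism $\Lambda\delta$ is induced by a morphism of families $U\to M'$.

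Forget the self-maps, and let $M''$ be the cofiber of this morphism. Then $CM''\simeq D$. Each map $U\to M'_x$ is null for dimensional reasons, so that $M''_x\simeq M'_x\vee\Sigma U$. The pointwise $p$-localization of $M''$ is the required family.
\end{proof}

\section{The suspended path object}\label{sec:path}

In this section $X$ is a simply connected finite complex with base vertex $x_0$. We define a family over $X$ with fiber $\Sigma\Om X$ and compare it with a family of Moore wedges. It plays for us the role that the based-path object plays in \cite{HL}.

\begin{defn}
Let $\Pi$ be the family whose value at $x$ is the space of paths from $x_0$ to $x$. The \emph{suspended path object} $E$ of $X$ is the cofiber of the morphism $\Pi_+\to S^0$ of families of pointed spaces that sends $\Pi$ to the non-base point.
\end{defn}

Thus $E_x$ is the unreduced suspension of $\Pi_x$, and $E_{x_0}\simeq\Sigma\Om X$. Although its values are in general infinite dimensional, $E$ behaves like a complex of the same dimension as $X$.

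\begin{lem}\label{lem:small}
Let $N\to N'$ be a morphism of families of pointed spaces over $X$ that is pointwise $q$-connected, where $q\geq\dim X$. Then every morphism $E\to N'$ lifts to $N$.
\end{lem}

\begin{proof}
The family $\Pi$ is the functor corepresented by $x_0$, so $\Map(\Pi_+,N)\simeq N_{x_0}$ by the Yoneda lemma. Moreover, $\Map(S^0,N)\simeq\Gamma(N)$. It follows that $\Map(E,N)$ is naturally equivalent to the fiber of the evaluation map $\Gamma(N)\to N_{x_0}$ over the base point. Now apply Lemma \ref{lem:lift}(2).
\end{proof}

We use this lemma twice. The first application shows that chain maps out of $E$ can be realized after one suspension.

\begin{prop}\label{prop:suspend}
Suppose that $\dim X\leq2p-2$. Let $M$ be a family of simply connected, $p$-local pointed spaces over $X$, and let $\varphi\colon CE\to CM$ be a morphism. Then there is a morphism $g\colon E\to\Om\Sigma M$ whose adjoint $\Sigma E\to\Sigma M$ induces the suspension of $\varphi$ on chains.
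\end{prop}

\begin{proof}
Scale $S^1$ by the map $\psi$ of degree $\lambda$, and scale $\Sigma M=S^1\wedge M$ by $\psi\wedge 1$. Then $C\Sigma M\simeq CS^1\otimes CM$ as families in $\bD^\psi$. There is a commutative diagram of families of pointed spaces, in which the mapping spaces are formed pointwise:
$$\xymatrix@C=1.4pc{
&\Map^\psi(S^1,\Sigma M)\ar[r]\ar[d]^{h^\psi}&\Map(S^1,\Sigma M)\ar[d]^{h}\\
\Map(R,CM)\ar[r]^-{s}&\Map^\psi(CS^1,C\Sigma M)\ar[r]&\Map(CS^1,C\Sigma M).}$$
The vertical maps are induced by $C$, the unlabeled maps forget $\psi$, and $s$ is induced by the functor $(CS^1,C\psi)\otimes-\colon\bD\to\bD^\psi$. The composite along the bottom row is the suspension equivalence $KCM\simeq\Om KC\Sigma M$, and $h$ is obtained by looping the unit $\Sigma M\to KC\Sigma M$.

Let $\varphi^\flat\colon E\to KCM$ be adjoint to $\varphi$. By Proposition \ref{prop:linear}, with $m=3$ and $d=1$, the morphism $h^\psi$ is pointwise $(2p-2)$-connected. Lemma \ref{lem:small} therefore provides a lift of $s\varphi^\flat$ along $h^\psi$. Let $g$ be the composite of this lift with the top row. Then $hg$ is the composite of $\varphi^\flat$ with the suspension equivalence, which is the adjoint form of the assertion.
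\end{proof}

The second application yields the theorem from which all our results on loop spaces follow.

\begin{thm}\label{thm:compress}
Let $X$ be a simply connected finite complex of dimension at most $2p-4$. There are a Moore wedge $M_0$ and a map
$$\gamma\colon\Sigma\Om X\to J_{p-2}(M_0)$$
such that the composite of $\gamma$ with $J_{p-2}(M_0)\to\Om\Sigma M_0$ is adjoint to a $p$-local equivalence $\Sigma^2\Om X\to\Sigma M_0$.
\end{thm}

\begin{proof}
We have $H_i(CE_x)\cong\widetilde H_{i-1}(\Om X;R)$, so Theorem \ref{thm:realize} applies to $CE$. We obtain a family $M$ of Moore wedges and an equivalence $\varphi\colon CE\to CM$. Let $g\colon E\to\Om\Sigma M$ be given by Proposition \ref{prop:suspend}. Its adjoint is pointwise an $R$-homology isomorphism of simply connected spaces.

By (\ref{eqn:james}) and Lemma \ref{lem:small}, the morphism $g$ lifts to $E\to J_{p-2}(M)$. Set $M_0=M_{x_0}$, and let $\gamma$ be the value of this lift at $x_0$.
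\end{proof}

\begin{rmk}
The order of the steps matters. Once we have passed to the fiber, the source $\Sigma\Om X$ is in general infinite dimensional, and (\ref{eqn:james}) gives no reason for a map to $\Om\Sigma M_0$ to factor through any finite stage of the James construction.
\end{rmk}

\section{The loops on a finite complex}\label{sec:loops}

Families have now served their purpose. In what follows we use only the statement of Theorem \ref{thm:compress}.

\subsection{Cohomology classes and reduced powers}

No hypothesis on torsion is needed in this subsection. We first answer the question of McGibbon and Wilkerson.

\begin{thm}\label{thm:steenrod}
Let $X$ be a simply connected finite complex of dimension at most $2p-4$. Then $\Sigma^2\Om X$ is $p$-locally a wedge of spheres and mod $p^r$ Moore spaces, and $\mathcal P^i$ is zero on $H^*(\Om X;\F_p)$ for all $i>0$. The whole Steenrod algebra acts trivially if and only if $H_*(\Om X;\Z)$ has no direct summand $\Z/p$.
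\end{thm}

\begin{proof}
The first assertion follows from Theorem \ref{thm:compress}, since $\Om X$ has homology of finite type. Reduced powers are stable and vanish on Moore spaces for degree reasons. The only remaining generator of the Steenrod algebra is the Bockstein, which is zero exactly when there is no summand $\Z/p$ in integral homology.
\end{proof}

The factorization through $J_{p-2}$ gives the following unstable refinement.

\begin{thm}\label{thm:classes}
Let $X$ be a simply connected finite complex of dimension at most $2p-4$, and let $a\in H^q(\Om X;R)$, where $q\geq1$. Then there is a map $\Om X\to Z_q$ under which a generator of $H^q(Z_q;R)\cong R$ pulls back to $a$.
\end{thm}

\begin{proof}
Let $M_0$ and $\gamma$ be as in Theorem \ref{thm:compress}, and let $\sigma$ denote the suspension isomorphism in cohomology. There is a class $b\in H^{q+1}(M_0;R)$ such that $\sigma b$ pulls back to $\sigma^2a$ under the equivalence $\Sigma^2\Om X\to\Sigma M_0$. By Lemma \ref{lem:hopf}, the class $b$ is induced by a map $c\colon M_0\to S^{q+1}_{(p)}$. Consider
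$$f=J_{p-2}(c)\circ\gamma\colon\Sigma\Om X\to J_{p-2}(S^{q+1}_{(p)}).$$
By naturality, the composite of $f$ with the map to $\Om S^{q+2}_{(p)}$ is adjoint to
$$\Sigma^2\Om X\to\Sigma M_0\xrightarrow{\Sigma c}S^{q+2}_{(p)},$$
which pulls the fundamental class back to $\sigma^2a$. Hence $f$ pulls a generator in degree $q+1$ back to $\sigma a$, and its adjoint $\Om X\to\Om J_{p-2}(S^{q+1}_{(p)})$ pulls a generator in degree $q$ back to $a$. Compose this adjoint with the map of Lemma \ref{lem:retract}.
\end{proof}

\subsection{The product decomposition}

\begin{thm}\label{thm:main}
Let $X$ be a simply connected finite complex of dimension at most $2p-4$, and let $r_q$ be the rank of $\pi_{q+1}(X)$. The following conditions are equivalent.
\begin{enumerate}
\item $H_*(\Om X;\Z)$ has no $p$-torsion.
\item $\Sigma\Om X$ is $p$-locally a wedge of spheres.
\item $\Om X_{(p)}\simeq\prod_{q\geq1}(Z_q)^{r_q}$, i.e., the decomposition (\ref{eqn:product}) holds at $p$.
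\end{enumerate}
\end{thm}

\begin{proof}
Each of (2) and (3) clearly implies (1).

Assume (1). Choose a homogeneous basis $a_1,a_2,\dots$ of the free $R$-module $\widetilde H^*(\Om X;R)$, in order of nondecreasing degree $q_1\leq q_2\leq\cdots$. Apply Theorem \ref{thm:classes} to $a_i$, compose with $Z_{q_i}\to\Om S^{q_i+1}_{(p)}$ if $q_i$ is odd, and take the adjoint. We obtain a map
$$f_i\colon\Sigma\Om X\to S^{q_i+1}_{(p)}$$
that pulls a generator back to $\sigma a_i$.

Let $V$ be the wedge of the targets of the $f_i$, and let $V_t$ be the wedge of the first $t$ of them. The sums $f_1+\cdots+f_t$, formed in the groups $[\Sigma\Om X,V_t]$, are compatible with the pinch maps $V_{t+1}\to V_t$. They therefore come from a map $\Sigma\Om X\to\lim_tV_t$. Only finitely many $a_i$ lie in each degree, so the connectivity of $V\to V_t$ tends to infinity, and $V\simeq\lim_tV_t$. The resulting map $\Sigma\Om X\to V$ induces an isomorphism on $H^*(-;R)$. Both spaces are simply connected, with $R$-homology of finite type, so (2) holds.

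Assume (2). Then $H=H_*(\Om X;R)$ is $R$-free. Let $L\subset H$ be the image of the Hurewicz homomorphism of $\Om X_{(p)}$. It is a free graded $R$-module, and it is closed under graded commutators, which are the images of Samelson products. The evaluation map $\Sigma\Om X_{(p)}\to X_{(p)}$ has a section after looping, so it induces a surjection of Pontryagin algebras. By the Bott--Samelson theorem, the loop homology of a wedge of spheres is generated by spherical classes. Consequently $L$ generates $H$ as an algebra.

Choose a homogeneous basis $x_1,x_2,\dots$ of $L$. Consider the monomials $x_1^{e_1}x_2^{e_2}\cdots$ in which almost all $e_i$ are zero, and $e_i\leq1$ whenever $x_i$ has odd degree. They span $H$. Indeed, any word in the $x_i$ can be reordered at the cost of shorter words, and $x^2=\frac12[x,x]$ lies in $L$ for $x\in L$ of odd degree. By \cite{MM}, $L\otimes\Q\cong\pi_*(\Om X)\otimes\Q$, and $H\otimes\Q$ is its enveloping algebra. Thus $L$ has rank $r_q$ in degree $q$, and the monomials are linearly independent by the Poincar\'e--Birkhoff--Witt theorem.

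Represent each $x_i$ by a map from a sphere to $\Om X_{(p)}$. If $x_i$ has even degree $q$, extend this map to a loop map defined on $\Om S^{q+1}$. Multiplying these maps in order gives a map from the weak product of their sources to $\Om X_{(p)}$. On $R$-homology it sends the standard basis to the basis of monomials. It is thus an $R$-homology isomorphism between simple spaces. The weak product is equivalent to the product, because each $r_q$ is finite. This proves (3).
\end{proof}

\begin{cor}\label{cor:anick}
Let $X$ be a simply connected finite complex such that $H_*(\Om X;\Z)$ has $p$-torsion for only finitely many primes $p$. Then Anick's conjecture holds for $X$. For almost all $p$ and for all $j\geq1$,
$$\pi_{j+1}(X)_{(p)}\cong\bigoplus_{q\text{ odd}}\pi_j(S^q)_{(p)}^{\,r_q}\oplus\bigoplus_{q\text{ even}}\pi_{j+1}(S^{q+1})_{(p)}^{\,r_q}.$$
\end{cor}

\begin{proof}
Exclude the torsion primes and the primes $p\leq\frac12\dim X+2$, and apply Theorem \ref{thm:main}.
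\end{proof}

\subsection{Formal spaces and the range of primes}

For rationally formal spaces, such as simply connected compact K\"ahler manifolds, there is a sufficient condition that involves only the cohomology ring.

\begin{cor}
Let $X$ be a simply connected, rationally formal, finite complex of dimension at most $2p-4$, and let $A=H^*(X;R)$. If $A$ and $\Tor^A(R,R)$ are torsion free, then (\ref{eqn:product}) holds at $p$.
\end{cor}

\begin{proof}
The Eilenberg--Moore spectral sequence \cite{EM} converges from $\Tor^A(R,R)$ to $H^*(\Om X;R)$. By formality, its differentials vanish after tensoring with $\Q$. Since $E_2$ is torsion free, it follows page by page that they vanish over $R$. Hence $H^*(\Om X;R)$ is torsion free, and so is $H_*(\Om X;R)$.
\end{proof}

We conclude by showing that little can be gained in the bound on the dimension.

\begin{ex}\label{ex:sharp}
Let $X=S^3\cup_{\alpha_1}e^{2p+1}$, where $\alpha_1\in\pi_{2p}(S^3)$ has order $p$. The Adams--Hilton model of $X$ is a tensor algebra on generators of degrees $2$ and $2p$, so its differential is zero. Thus $H_*(\Om X;\Z)$ is torsion free, and the cohomology suspension $\widetilde H^*(X;\F_p)\to H^{*-1}(\Om X;\F_p)$ is injective. Since $\mathcal P^1$ detects $\alpha_1$, it is nonzero on $H^2(\Om X;\F_p)$. The conclusions of Theorems \ref{thm:steenrod} and \ref{thm:main} both fail for $X$.

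For complexes of dimension at most $n$, the two theorems therefore hold when $2p\geq n+4$ and fail when $2p\leq n-1$. For each $n$, at most one odd prime is left undecided.
\end{ex}

\section{Appendix: Technical proofs}

\subsection{Proof of Proposition \ref{prop:linear}}

We first note that if $Y\to Y'$ is a morphism in $\bS^\psi$ whose underlying map is $q$-connected, then
\begin{equation}\label{eqn:loss}
\Map^\psi(U,Y)\to\Map^\psi(U,Y')\quad\text{is $(q-d-1)$-connected.}
\end{equation}
Indeed, the fibers of $\Map(U,Y)\to\Map(U,Y')$ are $(q-d-1)$-connected. Each fiber of the map in (\ref{eqn:loss}) is the equalizer of a pair of maps between two such fibers, and is thus $(q-d-2)$-connected.

By adjunction, $\Map^\psi(CU,CN)\simeq\Map^\psi(U,KCN)$. The map in the proposition is therefore obtained by applying $\Map^\psi(U,-)$ to the composite
$$N\to P_{p-1}N\to QN\to KCN,$$
in which each space carries the self-map induced by that of $N$. We treat the three maps in turn.

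By Theorem \ref{thm:goodwillie}(1), the first map is $\big(p(m-1)+1\big)$-connected. Since $m\geq3$,
$$p(m-1)+1=(m+2p-2)+(p-1)(m-3)>m+2p-3.$$

The third map is obtained by applying $\Om^\infty$ to $\Sigma^\infty N\to HR\wedge N$. As $N$ is $p$-local, the fiber of this map of spectra is $(\tau_{\geq1}\mathbb S_{(p)})\wedge N$, where $\mathbb S$ is the sphere spectrum. The first positive stable stem with $p$-torsion is $2p-3$, so the fiber is $(m+2p-4)$-connected. Thus the third map is also $(m+2p-3)$-connected. By (\ref{eqn:loss}), the first and third maps induce $(m-d+2p-4)$-connected maps on $\Map^\psi(U,-)$.

It remains to show that the second map induces an equivalence. Let $2\leq l\leq p-1$, and set
$$G=(\Theta_l\wedge N^{\wedge l})_{h\Sigma_l}.$$
The functor $\Map^\psi(U,-)$ preserves fiber sequences. By Theorem \ref{thm:goodwillie}(2), it suffices to prove that $\Map^\psi(U,\Om^\infty G)$ is contractible. This is the infinite loop space of the fiber of the self-map $\psi_*-\psi^*$ of the function spectrum $F(\Sigma^\infty U,G)$. We compute this self-map on homotopy groups.

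Since $G$ is $p$-local and $U$ is scaled, $\psi^*$ is multiplication by $\lambda$. Since $l!$ is a unit in $R$, the transfer shows that the natural map $\Theta_l\wedge N^{\wedge l}\to G$ has a homotopy section. The homomorphism
$$\pi_*F(\Sigma^\infty U,\Theta_l\wedge N^{\wedge l})\to\pi_*F(\Sigma^\infty U,G)$$
is therefore surjective, and it commutes with $\psi_*$. On its source, $\psi_*$ is induced by $1\wedge\psi^{\wedge l}$, which is multiplication by $\lambda^l$ because $N$ is scaled. Hence $\psi_*-\psi^*$ acts on the target as $\lambda^l-\lambda$. This is a unit in $R$, since $\lambda$ is a primitive root and $1\leq l-1\leq p-2$. The fiber is thus contractible.\hfill$\Box$

\subsection{Proof of Lemma \ref{lem:retract}}

If $q$ is even, then $S^{q+1}_{(p)}$ is an H-space \cite{Ad}, and so it is a retract of its James construction \cite{Ja}. We restrict the retraction to $J_{p-2}$ and take loops.

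Suppose that $q=2n-1$, and write $Y_k=J_k(S^{2n})$. All homology in this proof has coefficients in $\F_p$. The integral cohomology of $J(S^{2n})$ is a divided power algebra, so for $1\leq k\leq p-1$ we have $H^*(Y_k)\cong\F_p[y]/(y^{k+1})$, where $|y|=2n$. Filtering the cobar construction by word length gives a spectral sequence of algebras
$$E^2=\Ext_{H^*(Y_k)}(\F_p,\F_p)\Longrightarrow H_*(\Om Y_k).$$
Its $E^2$-term has a basis of monomials $u^\epsilon v^j$, with $\epsilon\in\{0,1\}$ and $j\geq0$. Here $u\in\Ext^1$ has total degree $2n-1$, and $v\in\Ext^2$ has total degree $2n(k+1)-2$.

Set $t=2n(p-1)$. Then $Y_{p-1}$ is obtained from $Y_{p-2}$ by attaching one cell along a map $w\colon S^{t-1}\to Y_{p-2}$. Let $\bar w\in H_{t-2}(\Om Y_{p-2})$ be the Hurewicz image of the adjoint of $w$. We claim that $\bar w\neq0$.

For $k=p-1$, the two lowest odd total degrees that occur in $E^2$ are $2n-1$ and $t+4n-3$. Since $t-1$ lies strictly between them, $H_{t-1}(\Om Y_{p-1})=0$. The boundary map
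$$H_{t-1}(\Om Y_{p-1},\Om Y_{p-2})\to H_{t-2}(\Om Y_{p-2})$$
is thus injective. By the relative Hurewicz theorem, its source is one dimensional and its image is spanned by $\bar w$. This proves the claim.

Now take $k=p-2$. The only basis monomial of total degree $t-2$ is $v$, so $v$ is a permanent cycle and detects a nonzero multiple of $\bar w$. Similarly, $u$ detects the class $\bar u$ of the bottom cell $S^{2n-1}\to\Om Y_{p-2}$. By multiplicativity the spectral sequence collapses, and the products $\bar u^\epsilon\bar w^j$ form a basis of $H_*(\Om Y_{p-2})$. Multiplying the inclusion of the bottom cell by $\Om w$, we obtain a mod $p$ homology isomorphism
$$S^{2n-1}\times\Om S^{t-1}\to\Om Y_{p-2}$$
between simple spaces of finite type. It is therefore a $p$-local equivalence. The localization of $Y_{p-2}$ is $J_{p-2}(S^{2n}_{(p)})$, and projection onto the first factor is the required map.\hfill$\Box$

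\begin{thebibliography}{99}

\bibitem{Ad}
\textbf{J\,F Adams}, \emph{The sphere, considered as an $H$-space mod $p$}, Quart. J. Math. Oxford (2) 12 (1961) 52--60

\bibitem{An86}
\textbf{D\,J Anick}, \emph{A loop space whose homology has torsion of all orders}, Pacific J. Math. 123 (1986) 257--262

\bibitem{An89a}
\textbf{D\,J Anick}, \emph{Hopf algebras up to homotopy}, J. Amer. Math. Soc. 2 (1989) 417--453

\bibitem{An89b}
\textbf{D\,J Anick}, \emph{Homotopy exponents for spaces of category two}, from: ``Algebraic topology (Arcata, 1986)'', Lecture Notes in Math. 1370, Springer (1989) 24--52

\bibitem{An92}
\textbf{D\,J Anick}, \emph{Single loop space decompositions}, Trans. Amer. Math. Soc. 334 (1992) 929--940

\bibitem{Av}
\textbf{L\,L Avramov}, \emph{Torsion in loop space homology}, Topology 25 (1986) 155--157

\bibitem{Ba}
\textbf{H-J Baues}, \emph{Commutator calculus and groups of homotopy classes}, London Math. Soc. Lecture Note Series 50, Cambridge Univ. Press (1981)

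\bibitem{Dw}
\textbf{W\,G Dwyer}, \emph{Tame homotopy theory}, Topology 18 (1979) 321--338

\bibitem{EM}
\textbf{S Eilenberg}, \textbf{J\,C Moore}, \emph{Homology and fibrations. I}, Comment. Math. Helv. 40 (1966) 199--236

\bibitem{Go2}
\textbf{T\,G Goodwillie}, \emph{Calculus II: Analytic functors}, $K$-Theory 5 (1991/92) 295--332

\bibitem{Go3}
\textbf{T\,G Goodwillie}, \emph{Calculus III: Taylor series}, Geom. Topol. 7 (2003) 645--711

\bibitem{HL}
\textbf{K Hess}, \textbf{R Levi}, \emph{An algebraic model for the loop space homology of a homotopy fiber}, Algebr. Geom. Topol. 7 (2007) 1699--1765

\bibitem{Ja}
\textbf{I\,M James}, \emph{Reduced product spaces}, Ann. of Math. (2) 62 (1955) 170--197

\bibitem{Le}
\textbf{J-M Lemaire}, \emph{Alg\`ebres connexes et homologie des espaces de lacets}, Lecture Notes in Math. 422, Springer (1974)

\bibitem{Lu}
\textbf{J Lurie}, \emph{Higher topos theory}, Ann. of Math. Studies 170, Princeton Univ. Press (2009)

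\bibitem{MW}
\textbf{C\,A McGibbon}, \textbf{C\,W Wilkerson}, \emph{Loop spaces of finite complexes at large primes}, Proc. Amer. Math. Soc. 96 (1986) 698--702

\bibitem{MM}
\textbf{J\,W Milnor}, \textbf{J\,C Moore}, \emph{On the structure of Hopf algebras}, Ann. of Math. (2) 81 (1965) 211--264

\bibitem{Ps}
\textbf{P Pstr\k{a}gowski}, \emph{Chromatic homotopy theory is algebraic when $p>n^2+n+1$}, Adv. Math. 391 (2021) 107958

\bibitem{St}
\textbf{L Stanton}, \emph{Loop space decompositions of moment-angle complexes associated to two dimensional simplicial complexes}, arXiv:2407.10781

\bibitem{ST}
\textbf{L Stanton}, \textbf{S Theriault}, \emph{Loop spaces of $n$-dimensional Poincar\'e duality complexes whose $(n-1)$-skeleton is a co-$H$-space}, arXiv:2502.15385

\bibitem{SV}
\textbf{L Stanton}, \textbf{F Vylegzhanin}, \emph{Anick's conjecture for polyhedral products}, arXiv:2506.15573

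\end{thebibliography}

\end{document}
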